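\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\hypersetup{hidelinks}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm2}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Hol}{\mathrm{Hol}}
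\newcommand{\coh}{\mathrm{coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\dbar}{\overline{\partial}}

\title[Holomorphic bundles and coherent sheaves]{Holomorphic bundles and coherent sheaves\\ on quantum flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a GAGA theorem for quantum flag manifolds of all Lie types. For $0<q<1$, every finitely generated projective right module of smooth sections with an integrable $\dbar$-operator comes from a coherent sheaf on the corresponding noncommutative projective scheme. No equivariance under the quantum group is assumed. The correspondence is exact and fully faithful, and it induces an equivalence of bounded derived categories. It applies to the flat connections of the calculi attached to tangent reduced decompositions. The proof rests on an estimate for approximate cocycles, obtained from a quantum Casimir element. On the quantum projective line we classify all holomorphic bundles, and we show that the theorem fails for left modules.
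\end{abstract}
\maketitle

\section{Introduction}
A quantum flag manifold $X_q$ carries two noncommutative versions of complex geometry. In the algebraic one, due to Lunts and Rosenberg \cite{LR} and recast by Backelin and Kremnizer \cite{BK}, $X_q$ is a noncommutative projective scheme, described by its category of coherent sheaves. In the differential one, $X_q$ is an algebra of functions with a Dolbeault complex, and a holomorphic vector bundle is a projective module with a flat $\dbar$-connection. For $q=1$ the two points of view agree, by the integrability theorem of Koszul and Malgrange \cite{KM} followed by Serre's GAGA theorem \cite{Se}. Relating them for noncommutative spaces is one of the motivations of noncommutative complex geometry; see \cite{BS}.

Covariant Dolbeault complexes were constructed by Heckenberger and Kolb for the irreducible flag manifolds \cite{HK}, and by \'O~Buachalla and Somberg for the full flag manifolds of type $A$ \cite{OS}. Carotenuto, Hohlweg and Papi \cite{CHP} determined all the reduced decompositions of $w_0$ whose quantum root vectors define a first order calculus. These are the \emph{tangent} decompositions, and they exist outside types $E_8$, $F_4$ and $G_2$. The purpose of this paper is to determine the holomorphic bundles that such calculi define.

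Comparisons with the algebraic side have so far concerned homogeneous bundles. There are Borel--Weil theorems \cite{KLS,CDO,OS}, and Tanisaki \cite{Ta} identified the Dolbeault cohomology of equivariant bundles on irreducible flag manifolds with the derived induction of \cite{APW}. In these results the quantum group acts on the complex. For an arbitrary flat connection it does not, and it is not clear that any twist of the bundle has a holomorphic section. The problem is nontrivial already on the quantum projective line, where a line bundle has many holomorphic structures; their gauge equivalence is studied in \cite{BGK}. The closest general result known to us is the description, by Polishchuk and Schwarz, of the holomorphic bundles on a noncommutative two-torus in terms of the derived category of an elliptic curve \cite{PS,Po}.

Fix $0<q<1$. Let $\cO$ be the quantum coordinate algebra of $G$, and let $\cA\supset\cO$ be the algebra of smooth functions defined in Subsection \ref{sec:smooth}. A holomorphic vector bundle on the full flag manifold $X_q$ is a finitely generated projective right $\cA$-module $M$ with a compatible action of $U_q(\mathfrak b)$ (Definition \ref{def:hol}). For a tangent decomposition this is the same thing as a flat connection (Proposition \ref{prop:flat}), but the definition makes sense in every type. Let $M^\alg$ be the sum of the finite-dimensional $U_q(\mathfrak b)$-submodules of $M$. Our main result, Theorem \ref{thm:gaga}, is the following.

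\begin{thm2}
Let $\g$ be a complex simple Lie algebra and let $0<q<1$.
\begin{enumerate}
\item For every holomorphic vector bundle $M$ on $X_q$, the module $M^\alg$ is a coherent sheaf, and $M^\alg\otimes_\cO\cA\cong M$.
\item The functor $M\mapsto M^\alg$ is exact and fully faithful. Its essential image consists of the coherent sheaves $\cF$ for which $\cF\otimes_\cO\cA$ is projective and $\Tor^\cO_i(\cF,\cA)=0$ for $i>0$.
\item It induces an equivalence $D^b(\Hol(X_q))\simeq D^b(\coh(X_q))$.
\item The inclusion $M^\alg\subseteq M$ induces isomorphisms in cohomology.
\end{enumerate}
\end{thm2}
\noindent Statements (1)--(3) hold for all the partial quantum flag manifolds too (Corollary \ref{cor:partial}).

Two features have no classical counterpart. First, the image in (2) contains the locally free sheaves but can be larger. On the quantum projective line it consists of all coherent sheaves without torsion at one distinguished point (Theorem \ref{thm:P1}). This classifies the holomorphic bundles and accounts for the non-uniqueness just mentioned. In higher rank we have only the homological description in (2). Second, the side matters: for $0<q<1$ there is a nonzero holomorphic \emph{left} module with $M^\alg=0$ (Proposition \ref{prop:left}).

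The main step is to show that every sufficiently positive twist of $M$ is generated by holomorphic sections. We correct approximately holomorphic sections by solving a $\dbar$-equation with estimates, as in the classical method of H\"ormander \cite{Ho}. No K\"ahler structure is used. In its place we use a quantum Casimir element \cite{Dr}, which is a sum of squares of $L$-operators. The center acts on Borel cohomology through a character \cite{CO}, and we prove a quantitative form of this fact (Lemma \ref{lem:stab}). After twisting by a dominant weight $\lambda$, an arbitrary connection becomes a perturbation of relative size $\max_iq^{(\lambda,\alpha_i)}$. Related asymptotics, for Clebsch--Gordan coefficients, are studied in \cite{BGN}; we do not use them.

\subsection{Summary of the paper}
The first part sets up the differential side. Section \ref{sec:prelim} recalls the facts we need on quantum groups and defines smooth functions. Section \ref{sec:hol} defines holomorphic bundles and relates them to tangent decompositions. The second part contains the comparison. Section \ref{sec:coh} recalls coherent sheaves. Section \ref{sec:gaga} reduces the main theorem to Theorem \ref{thm:AB}, a statement on holomorphic sections, and treats partial flag manifolds and the projective line. Section \ref{sec:proof} proves Theorem \ref{thm:AB}.

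\vskip10pt
\centerline{\large\bf First part: holomorphic bundles}

\section{Preliminaries on quantum groups and smooth functions}\label{sec:prelim}
General references for this section are \cite{Ja,KS,NT}.

\subsection{Quantized enveloping algebras and coordinate algebras}
Let $\g$ be a complex simple Lie algebra, with simple roots $\alpha_i$, root lattice $Q$, positive cone $Q^+$, weight lattice $\cP$, dominant weights $\cP^+$ and Weyl vector $\rho$. Short roots have square length $2$. We write $\mu\leq\nu$ if $\nu-\mu\in Q^+$. Fix $0<q<1$, and let $U=U_q(\g)$ be defined over $\bC$ with the conventions of \cite{CHP}:
\[
\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i.
\]
It is a Hopf $*$-algebra with $E_i^*=K_iF_i$ and $K_i^*=K_i$. Let $U^+$, $U^-$, $U^0$ be generated by the $E_i$, the $F_i$, the $K_i^{\pm1}$ respectively, and put $B=U_q(\mathfrak b)=U^0U^+$. All modules are graded by $\cP$, and $K_\gamma$ acts in weight $\mu$ by $q^{(\gamma,\mu)}$. For $\lambda\in\cP$ we denote by $\bC_\lambda$ the one-dimensional $B$-module of weight $\lambda$, and by $\chi_\lambda$ its character. For $\lambda\in\cP^+$ put
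\[
\epsilon_\lambda=\max_i q^{(\lambda,\alpha_i)},\qquad \theta_\lambda=q^{-2(\lambda,\rho)} .
\]
The phrase ``for $\lambda\gg0$'' means ``whenever $\epsilon_\lambda$ is small enough''.

Let $V_\nu$ be the irreducible unitary module of highest weight $\nu\in\cP^+$. The algebra $\cO=\cO_q(G)$ is spanned by the matrix coefficients $u_{\xi,v}\colon X\mapsto\langle\xi,Xv\rangle$ of these modules. We let $U$ act on it by $Xu_{\xi,v}=u_{\xi,Xv}$, so that
\[X(ab)=(X_{(1)}a)(X_{(2)}b).\]
Write $\cO_\mu$ for the weight spaces, $\cO^\nu$ for the coefficients of $V_\nu$, and $\cO^\nu_\mu$ for the intersections. The algebra $\cO$ is a Noetherian domain \cite[Ch.~9]{Jo} of finite global dimension \cite[\S2]{BG}.

Let $V$ be a finite-dimensional unitary $U$-module with orthonormal basis $(v_k)$. The elements $\sum_kv_k\otimes S(u_{v_k,v_j})$ are invariant, and form a basis of the right $\cO$-module $V\otimes\cO$. This gives the tensor identity
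\begin{equation}\label{eq:tensor}
V\otimes\cO\cong\cO^{\oplus\dim V},
\end{equation}
compatible with both actions. For a unit vector $v$ of weight $\mu$ we have $\sum_ku_{v_k,v}^*u_{v_k,v}=1$. Hence $\cO$ is strongly graded: $1\in\cO_{-\mu}\cO_\mu$ for all $\mu$.

\subsection{Orthogonality relations}
Let $h$ be the Haar state, $\|a\|=h(a^*a)^{1/2}$ the $L^2$-norm, and $|a|$ the $C^*$-norm. Then $\|ab\|\leq|a|\,\|b\|$. With $d_\nu=\operatorname{Tr}_{V_\nu}K_{2\rho}$, the Schur relations on $V_\nu$ read
\[
h(u_{\xi,v}^*u_{\eta,w})=\frac{\langle v,w\rangle\langle\eta,K_{-2\rho}\xi\rangle}{d_\nu},\qquad
h(u_{\xi,v}u_{\eta,w}^*)=\frac{\langle\xi,\eta\rangle\langle w,K_{2\rho}v\rangle}{d_\nu}.
\]
In particular the action of $U$ on $\cO$ is a $*$-representation. If $(e_k)$ is an orthonormal basis of $\cO^\nu_\mu$, then $\sum_ke_ke_k^*$ is invariant under the left coaction. It therefore equals its Haar value:
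\begin{equation}\label{eq:bergman}
\sum_ke_ke_k^*=\kappa(\nu,\mu)\,1,\qquad \kappa(\nu,\mu)=\dim(V_\nu)_\mu\; q^{2(\rho,\mu)}d_\nu .
\end{equation}
Let $\mathsf p$ be Kostant's partition function, which has polynomial growth. Since $\dim(V_\nu)_{\nu-\gamma}\leq\mathsf p(\gamma)$, we have $\theta_\nu\leq d_\nu\leq c_0\theta_\nu$ with $c_0=\sum_\gamma\mathsf p(\gamma)q^{2(\rho,\gamma)}$. Hence
\begin{equation}\label{eq:kappa}
\kappa(\nu,\nu)\geq1,\qquad \kappa(\nu,\mu)\leq c_0\,\mathsf p(\nu-\mu)\,q^{-2(\rho,\nu-\mu)} .
\end{equation}
Suppose that $b_1,\dots,b_m\in\cO^\nu_\mu$ are the images of an orthonormal basis under a linear map of norm at most $t$. Then the row $(b_j)$ is the row $(e_k)$ times a scalar matrix of norm at most $t$, so that
\begin{equation}\label{eq:row}
\Bigl|\sum_jb_jb_j^*\Bigr|\leq\kappa(\nu,\mu)\,t^2 .
\end{equation}

\subsection{\texorpdfstring{$L$}{L}-operators and the Casimir element}
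The universal $R$-matrix $\cR$ is the product of the operator $q^{(\mathrm{wt},\mathrm{wt})}$ and a series $1+\sum_{\gamma>0}\Theta_\gamma$. Here $\Theta_\gamma\in U^+_\gamma\otimes U^-_{-\gamma}$, and $\Theta_{\alpha_i}$ is a nonzero multiple of $E_i\otimes F_i$. It satisfies $\cR^*=\cR_{21}$.

Take $V=V_{2\rho}$, with an orthonormal basis of vectors of weights $\xi_r\in Q$. Evaluating the second leg of $\cR$ in $V$ gives a matrix $L=(l_{rs})$ with entries in $B$. Let $\cL$ be the span of the entries, and set
\[
\bar l_{rs}=q^{2(\rho,\xi_s)}\,l_{rs}^*\in U^-U^0,\qquad C=\sum_{r,s}\bar l_{rs}\,l_{rs}.
\]
We abbreviate the last sum to $C=\sum_l\bar l\,l$.

\begin{lem}\label{lem:L}\
\begin{enumerate}
\item[(a)] $\Delta(l_{rs})=\sum_tl_{rt}\otimes l_{ts}$ and $l_{rs}\in K_{\xi_r}U^+_{\xi_s-\xi_r}$. If $\xi_r=\xi_s$, then $l_{rs}=\delta_{rs}K_{\xi_r}$. For every $i$, some entry is a nonzero multiple of $K_\gamma E_i$ for some $\gamma\in Q$.
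\item[(b)] $\cL\,\cL^*\subseteq\cL^*\cL$, where products denote linear spans.
\item[(c)] $C$ is central. On a module of highest weight $\nu$ it acts by $C_\nu=\sum_sq^{2(\nu+\rho,\xi_s)}$.
\item[(d)] $\theta_\nu^2\leq C_\nu\leq c_1\theta_\nu^2$ for all $\nu\in\cP^+$, with $c_1$ independent of $\nu$. For $\lambda\gg0$ one has $C_\lambda\leq q^2C_\nu$ for all dominant $\nu>\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from the shape of $\cR$ and from $(\Delta\otimes\id)\cR=\cR_{13}\cR_{23}$.

For (b), evaluate the outer legs of the Yang--Baxter equation in $V$. This gives $L_1^*R_{13}L_3=L_3R_{13}L_1^*$, where $R$ is the action of $\cR$ on $V\otimes V$. The entries on the left lie in $\cL^*\cL$. The entries on the right are obtained from the products $l\,(l')^*$ by applying a partial transpose of $R$. That matrix is triangular with nonzero diagonal, hence invertible.

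For (c), $C$ is the partial quantum trace of $L^*L=\cR_{21}\cR$ over $V$, which is central by \cite{Dr}. Its eigenvalue is read off on a highest weight vector.

For (d), the lowest weight $-2\rho$ of $V$ has multiplicity one. It contributes $t_\nu=q^{-4(\nu+\rho,\rho)}$ to $C_\nu$, and each other weight contributes at most $\epsilon_\nu^2t_\nu$. Finally $t_\lambda\leq q^4t_\nu$ when $\nu>\lambda$.
\end{proof}

Since $C$ is a sum of squares, every $l_{rs}$ and every $\bar l_{rs}$ has norm at most a constant times $C_\nu^{1/2}$ on $V_\nu$.

\subsection{Smooth functions}\label{sec:smooth}
For $k\geq0$ put $\|a\|_k=\|C^{k/2}a\|$, and let $\cH^k_\mu$ be the completion of $\cO_\mu$ in this norm. By the definition of $C$,
\begin{equation}\label{eq:sob}
\|a\|_{k+1}^2=\sum_{r,s}q^{2(\rho,\xi_s)}\,\|l_{rs}a\|_k^2 .
\end{equation}
We define
\[\cA_\mu=\bigcap_k\cH^k_\mu,\qquad \cA=\bigoplus_{\mu\in\cP}\cA_\mu .\]
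Thus $\cA_\mu$ consists of the vectors of weight $\mu$ all of whose derivatives by elements of $U$ are square integrable. The algebra of smooth functions on the full quantum flag manifold $X_q$ is $\cA_0$.

\begin{lem}\label{lem:smooth}\
\begin{enumerate}
\item[(a)] $\cA$ is a $*$-subalgebra of the $C^*$-completion of $\cO$, and it is a $U$-module algebra. Left multiplication by an element of $\cA$ is bounded in every norm $\|\cdot\|_k$.
\item[(b)] If $x\in\Mat_n(\cA_0)$ is invertible over the $C^*$-completion, then $x^{-1}\in\Mat_n(\cA_0)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a). The space $\cA_\mu$ consists of the series $\sum_\nu a^\nu$, with $a^\nu\in\cO^\nu_\mu$, such that $\|a^\nu\|=O(\theta_\nu^{-k})$ for all $k$. By \eqref{eq:kappa} and \eqref{eq:row} we may replace $\|a^\nu\|$ by $|a^\nu|$ in this condition. So the series converge in the $C^*$-norm, and $\cA$ is stable under $*$. It is closed under products because $\cO^\nu\cO^{\nu'}\subseteq\bigoplus_{\nu''\leq\nu+\nu'}\cO^{\nu''}$. It is stable under $U$ because $U$ is generated by $U^0$, $\cL$ and $\cL^*$. The Leibniz rule extends by continuity. The last assertion follows by induction on $k$ from \eqref{eq:sob} and Lemma \ref{lem:L}(a).

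(b). Approximating $x^{-1}$ by matrices over $\cO_0$, we reduce to $x=1-y$ with $|y|<1$. Let $X$ be a product of $k$ entries of $L$. The diagonal entries of $L$ fix $y$. Hence $X(y^m)$ is a sum of polynomially many products of $m$ factors, in each of which all but a bounded number of factors equal $y$. The remaining factors range over a finite set. By \eqref{eq:sob}, $\sum_m\|y^m\|_k<\infty$ for every $k$.
\end{proof}

\section{Holomorphic bundles and tangent reduced decompositions}\label{sec:hol}
\subsection{Holomorphic bundles}
We call a graded right module $M$ over $\cO$ or $\cA$ a \emph{$B$-module sheaf} if $B$ acts on it, with $U^0$ acting through the grading, so that
\begin{equation}\label{eq:leibniz}
X(ma)=(X_{(1)}m)(X_{(2)}a),\qquad X\in B .
\end{equation}

\begin{defn}\label{def:hol}
A \emph{holomorphic vector bundle} on $X_q$ is a $B$-module sheaf over $\cA$ which is finitely generated and projective over $\cA$. These form an exact category $\Hol(X_q)$. Its morphisms are the maps that are linear over $\cA$ and $B$, and its exact sequences are those that are exact as sequences of modules.
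\end{defn}

Since $\cA$ is strongly graded, such a module has the form $M=p\cA^n$ for an idempotent $p\in\Mat_n(\cA_0)$. It is recovered from the projective $\cA_0$-module $M_0$ as $M_0\otimes_{\cA_0}\cA$. The weight space $M_\lambda$ is the module of sections of the twist of $M_0$ by the line bundle $\cA_\lambda$. The kernel of a surjective morphism in $\Hol(X_q)$ lies in $\Hol(X_q)$.

For any $B$-module $M$ we put
\[H^k(M,\lambda)=\Ext^k_B(\bC_\lambda,M),\]
computed among $\cP$-graded modules. In particular $H^0(M,\lambda)=\{s\in M_\lambda\mid E_is=0\text{ for all }i\}$ is the space of \emph{holomorphic sections} of the twist by $\lambda$.

\subsection{Flat connections}
Let $T\subseteq\bigoplus_{\gamma>0}U^+_\gamma$ be a finite-dimensional graded quantum tangent space, so that $\Delta(T)\subseteq(T\oplus\bC)\otimes B$. Put
\[T^{(2)}=\Bigl\{\sum X\otimes Y\in T\otimes T\ \Big|\ \sum XY\in T\Bigr\}.\]
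In degrees one and two the maximal prolongation of the associated calculus is given by $\Hom(T,\cA)$ and $\Hom(T^{(2)},\cA)$; see \cite[Ch.~14]{KS}. The differentials are
\[(\dbar a)(X)=Xa,\qquad (\dbar\omega)\Bigl(\sum X\otimes Y\Bigr)=\sum X\omega(Y)-\omega\Bigl(\sum XY\Bigr).\]
The right module structure on one-forms is $(\omega a)(X)=\omega(X_{(1)})\,X_{(2)}a$, with $\omega(1)=0$. The forms of weight zero make up the Dolbeault complex of $X_q$.

A right connection on $M_0$ extends uniquely to $M=M_0\otimes_{\cA_0}\cA$ by the Leibniz rule. It is then the same as a weight-preserving linear map $T\otimes M\to M$ satisfying \eqref{eq:leibniz} for $X\in T$. Its curvature takes the value $\sum X(Ym)-(\sum XY)m$ on $\sum X\otimes Y\in T^{(2)}$. So the connection is flat exactly when it makes $M$ a module over the algebra $U(T)$ generated by $T$, subject to the relations $\sum X\cdot Y=\sum XY$ for $\sum X\otimes Y\in T^{(2)}$.

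Consequently, \emph{if the natural map $U(T)\to U^+$ is an isomorphism, then flat connections are the same as holomorphic structures}. This holds in every type when $T$ is spanned by the monomials in the $E_i$ of degrees $1$ to $5$, because the Serre relations have degree at most $5$. We now check it for the calculi of \cite{CHP}.

Let ${\bf i}$ be a tangent reduced decomposition of $w_0$, with negative quantum root vectors $F_\beta$. The elements $x_\beta=(F_\beta K_\beta)^*$ lie in $U^+$, and by \cite[\S9]{CHP} they span a quantum tangent space $T_{\bf i}$.

\begin{prop}\label{prop:flat}
If ${\bf i}$ is tangent, then $U(T_{\bf i})\cong U^+$. Hence $\Hol(X_q)$ is the category of finitely generated projective right $\cA_0$-modules with a flat connection for this calculus.
\end{prop}
\begin{proof}
We use two facts from \cite[\S\S5.5--5.6 and \S8]{CHP}. First, up to commutation, the convex order begins with the roots containing a cominuscule simple root $\alpha$. It continues with an order of the same kind on the remaining roots. Second, in $\Delta(x_\beta)-1\otimes x_\beta$ the left tensor factors involve only root vectors $x_\gamma$ with $\gamma$ equal to or preceding $\beta$.

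Grade $B=\bigoplus_jB^{(j)}$ by the coefficient of $\alpha$. Write $T_{\bf i}=\fu\oplus T'$, with $\fu\subseteq B^{(1)}$ and $T'\subseteq B^{(0)}$. By the second fact, each $y\in\fu$ has the property
\begin{equation}\label{eq:coinv}
\text{the component of $\Delta(y)$ in $B^{(0)}\otimes B^{(1)}$ is $1\otimes y$.}
\end{equation}
By the PBW theorem, a basis $(y_k)$ of $\fu$ is a basis of the left $B^{(0)}$-module $B^{(1)}$. If $y=\sum z_ky_k$ satisfies \eqref{eq:coinv}, then $\Delta(z_k)=1\otimes z_k$, so each $z_k$ is a scalar. Thus \eqref{eq:coinv} characterizes $\fu$ inside $B^{(1)}$. It is preserved by the action $y\triangleleft Z=S(Z_{(1)})yZ_{(2)}$ of $Z\in B^{(0)}$. For $y\in\fu$ and $X\in T'$ we therefore have
\[yX=X_{(1)}\,(y\triangleleft X_{(2)})\in(T'\oplus\bC)\,\fu,\]
and this is one of the relations of $U(T_{\bf i})$.

The Levendorskii--Soibelman relation \cite{LS} between two root vectors in $\fu$ involves only intermediate roots, which also contain $\alpha$. By homogeneity it is quadratic, so it holds in $U(T_{\bf i})$ too. Repeating the argument for $T'$, we see that the ordered monomials in the $x_\beta$ span $U(T_{\bf i})$. Their images form a basis of $U^+$.
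\end{proof}

\begin{rem}
The proof presents $U^+$ as a quadratic-linear algebra with a PBW basis. By Priddy's theorem \cite{Pr}, its Koszul complex computes $\Ext$. That complex is the Dolbeault complex of the connection, so the groups $H^k(M,0)$ are the Dolbeault cohomology groups of $M_0$.
\end{rem}

\vskip10pt
\centerline{\large\bf Second part: coherent sheaves and the comparison}

\section{Coherent sheaves on quantum flag manifolds}\label{sec:coh}
Following \cite{BK}, a \emph{coherent sheaf} on $X_q$ is a finitely generated $B$-module sheaf over $\cO$ on which $B$ acts locally finitely. These form an abelian category $\coh(X_q)$. By \cite{BK} it is the category of coherent sheaves on the noncommutative projective scheme of \cite{LR}, whose homogeneous coordinate ring is $\bigoplus_\lambda H^0(\cO,\lambda)$. We use this equivalence only in Subsection \ref{sec:P1}.

A coherent sheaf is \emph{locally free} if it is projective over $\cO$. Examples are the line bundles $\cO(-\lambda)=\bC_\lambda\otimes\cO$. Morphisms from $\cO(-\lambda)$ to a $B$-module sheaf $M$ are the same as elements of $H^0(M,\lambda)$.

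For a coherent sheaf $\cF$ put $\cF^\an=\cF\otimes_\cO\cA$. For a $B$-module sheaf $M$, let $M^\alg$ be the sum of its finite-dimensional $B$-submodules; it is an $\cO$-submodule. If $M$ is a $B$-module sheaf over $\cA$, then
\begin{equation}\label{eq:adj}
\Hom(\cF^\an,M)=\Hom(\cF,M^\alg).
\end{equation}

\begin{lem}\label{lem:gen}
Let $M$ be a $B$-module sheaf and let $m\in M^\alg$. Then $m\in H^0(M,\lambda)\,\cO$ for $\lambda\gg0$. In particular every coherent sheaf is a quotient of a finite sum of line bundles.
\end{lem}
\begin{proof}
We may assume that $m$ has weight $\mu$. Let $V$ be the irreducible module of lowest weight $\mu-\lambda$. As a $U^+$-module, $V$ is the quotient of $U^+$ by the left ideal generated by the elements $E_i^{n_i+1}$, where $n_i=\langle\lambda-\mu,\alpha_i^\vee\rangle$. For $\lambda\gg0$ these elements kill $m$. So there is a $B$-linear map $\bC_\lambda\otimes V\to M$ whose image contains $m$. It extends to $\bC_\lambda\otimes V\otimes\cO$, which is a sum of copies of $\cO(-\lambda)$ by \eqref{eq:tensor}.
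\end{proof}

\begin{lem}\label{lem:line}
Let $P$ be a finite sum of line bundles. Then $(P^\an)^\alg=P$, and $H^k(P^\an/P,\lambda)=0$ for all $k$ and $\lambda$.
\end{lem}
\begin{proof}
Tensoring with $\bC_\mu$ on the left only shifts the grading, so we may take $P=\cO$. Let $a\in\cA^\alg$ be a weight vector. If its component $a^\nu$ is nonzero, then $U^+a^\nu$ contains a nonzero vector of weight $\nu$, and hence so does $U^+a$. This allows only finitely many $\nu$, so $a\in\cO$.

For a $U$-module $N$ we have $H^k(N,\lambda)=\Ext^k_U(U\otimes_B\bC_\lambda,N)$. Hence $C-C_\lambda$ acts by zero on this space. On the other hand $C-C_\lambda$ is bijective on $\cA/\cO$, because $C_\nu\to\infty$.
\end{proof}

\section{The GAGA theorem}\label{sec:gaga}
\subsection{Reduction to a statement on holomorphic sections}
All the analysis is contained in the following statement, which we prove in Section \ref{sec:proof}.

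\begin{thm}\label{thm:AB}
Let $\phi\colon M\to M''$ be a surjective morphism of holomorphic vector bundles. For $\lambda\gg0$ the following hold.
\begin{enumerate}
\item[(A)] The space $H^0(M,\lambda)$ is finite-dimensional and generates the $\cA$-module $M$.
\item[(B)] The map $H^0(M,\lambda)\to H^0(M'',\lambda)$ is surjective.
\end{enumerate}
\end{thm}

Let $\cV\subseteq\coh(X_q)$ be the full subcategory of the sheaves $\cF$ such that $\cF^\an$ is projective and $\Tor_i^\cO(\cF,\cA)=0$ for all $i>0$. It contains the locally free sheaves.

\begin{thm}\label{thm:gaga}\
\begin{enumerate}
\item For $M\in\Hol(X_q)$, the module $M^\alg$ is a coherent sheaf, and the map $(M^\alg)^\an\to M$ is an isomorphism.
\item The functor $M\mapsto M^\alg$ is an equivalence of exact categories $\Hol(X_q)\to\cV$, with inverse $\cF\mapsto\cF^\an$.
\item It induces an equivalence $D^b(\Hol(X_q))\simeq D^b(\coh(X_q))$.
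\item The map $H^k(M^\alg,\lambda)\to H^k(M,\lambda)$ is bijective for all $k$ and $\lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
We first show that $M\mapsto M^\alg$ is exact on $\Hol(X_q)$. It is clearly left exact. Let $M\to M''$ be surjective and let $m\in(M'')^\alg$. By Lemma \ref{lem:gen}, for $\lambda\gg0$ we can write $m=\sum s_ja_j$ with $s_j\in H^0(M'',\lambda)$ and $a_j\in\cO$. By (B) the $s_j$ lift to $H^0(M,\lambda)$, so $m$ lifts to $M^\alg$.

(1). By (A) there is a surjection $P_0^\an\to M$, where $P_0$ is a finite sum of line bundles. Its kernel is again a holomorphic bundle. Continuing, we get a resolution
\begin{equation}\label{eq:res}
\cdots\to P_1^\an\to P_0^\an\to M\to0,
\end{equation}
in which each $P_j$ is a finite sum of line bundles and all the kernels lie in $\Hol(X_q)$. By exactness and Lemma \ref{lem:line}, applying $(\cdot)^\alg$ gives a resolution $P_\bullet\to M^\alg$. So $M^\alg$ is coherent. Tensoring $P_\bullet$ with $\cA$ gives back \eqref{eq:res}. Hence $(M^\alg)^\an\cong M$ and $M^\alg\in\cV$.

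(2). Full faithfulness follows from (1) and \eqref{eq:adj}. Let $\cF\in\cV$, and choose a resolution $P_\bullet\to\cF$ by finite sums of line bundles, using Lemma \ref{lem:gen}. By the definition of $\cV$, the complex $P_\bullet^\an\to\cF^\an$ is a resolution of a holomorphic bundle, and its kernels lie in $\Hol(X_q)$. Applying $(\cdot)^\alg$ gives $(\cF^\an)^\alg\cong\cF$. The functor $(\cdot)^\an$ is exact on $\cV$ by the vanishing of $\Tor_1$.

(3). The long exact sequence of $\Tor$ shows that $\cV$ is closed under extensions and under kernels of epimorphisms. It is also closed under direct summands. Since $\cO$ has finite global dimension, every coherent sheaf has a finite resolution by locally free sheaves, which lie in $\cV$. Under these conditions $D^b(\cV)\to D^b(\coh(X_q))$ is an equivalence \cite[\S12]{Ke}.

(4). By the proof of (1), the modules $P_j^\an/P_j$ form a left resolution of $M/M^\alg$. All their cohomology groups vanish by Lemma \ref{lem:line}. Hence $H^k(M/M^\alg,\lambda)$ is isomorphic to $H^{k+j}(N_j,\lambda)$ for every $j$, where $N_j$ is the $j$-th syzygy. This group is zero for large $j$, since $U^+$ has finite global dimension by the PBW theorem.
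\end{proof}

In concrete terms, \eqref{eq:res} shows that every flat connection is gauge equivalent to the one on the cokernel of a matrix with entries in the homogeneous coordinate ring.

\subsection{Partial flag manifolds}
Let $J$ be a set of simple roots. Let $U_J$ be generated by $U^0$ and by the $E_i,F_i$ with $\alpha_i\in J$, and let $B_J=U_JU^+$ be the parabolic subalgebra. Let $\cA^J\subseteq\cA$ be the subalgebra of $U_J$-finite vectors; it is stable under $B_J$.

A holomorphic vector bundle on the partial flag manifold $X_{q,J}$ is a module $p(\cA^J)^n$, with $p$ a $U_J$-invariant idempotent, together with an action of $B_J$. This action must extend the given action of $U_J$ and satisfy \eqref{eq:leibniz}. Coherent sheaves on $X_{q,J}$ are defined as in Section \ref{sec:coh}, with $B_J$ in place of $B$. For an irreducible flag manifold, $B_J$ is generated over $U_J$ by the space $\fu$ of Proposition \ref{prop:flat}, with quadratic relations. In that case holomorphic structures are the flat connections for the calculus of \cite{HK}.

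\begin{cor}\label{cor:partial}
Parts {\rm(1)--(3)} of Theorem \ref{thm:gaga} hold for $X_{q,J}$, with $\cA^J$ in place of $\cA$.
\end{cor}
\begin{proof}
Let $M=p(\cA^J)^n$ be a holomorphic bundle on $X_{q,J}$. Then $\widetilde M=M\otimes_{\cA^J}\cA=p\cA^n$ lies in $\Hol(X_q)$ and carries an action of $B_J$. Let $m\in\widetilde M^\alg$ be a weight vector. As in Lemma \ref{lem:line}, only finitely many irreducible $U_J$-modules occur in its Peter--Weyl components, so $m\in M$. The space $\widetilde M^\alg$ is stable under the $F_i$ with $\alpha_i\in J$, because $[E_j,F_i]\in U^0$. Hence $M^\alg=\widetilde M^\alg$ is a coherent sheaf on $X_{q,J}$. The functor $M\mapsto M^\alg$ is exact, because short exact sequences of bundles split as sequences of modules.

Now let $\cF$ be a coherent sheaf on $X_{q,J}$. Choose a resolution $(P_\bullet,d)$ with $P_j=D_j\otimes\cO$, where the $D_j$ are finite-dimensional $B_J$-modules. As a $U_J$-module, $D_j$ is a direct summand of a $U$-module. By \eqref{eq:tensor}, each $P_j$ is therefore the image of a $U_J$-invariant idempotent matrix, and $d$ is given by matrices with invariant entries.

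The sheaf $\cF$ lies in $\cV$ if and only if there are $\cA$-linear maps $s$ on $P_\bullet^\an$ with $dsd=d$, and with $ds+sd=1$ in positive degrees. The orthogonal projection of $\cA$ onto its $U_J$-invariants is a bimodule map over the invariants in $\cO$. Applying it to the entries of $s$, we may take $s$ invariant.

So $\cF\in\cV$ if and only if $\cF\otimes_\cO\cA^J$ is projective and $\Tor_i^\cO(\cF,\cA^J)=0$ for $i>0$. In that case $\cF\otimes_\cO\cA^J$ is the image of an invariant idempotent, and it is the $U_J$-finite part of $\cF^\an$. Parts (1) and (2) now follow from Theorem \ref{thm:gaga}. The proof of (3) is unchanged.
\end{proof}

\subsection{The quantum projective line}\label{sec:P1}
Let $\g=\mathfrak{sl}_2$, and identify $\cP$ with $\mathbb Z$. Let $v_\pm$ be orthonormal weight vectors of $V_1$, and put $a=u_{v_+,v_+}$ and $b=u_{v_-,v_+}$. These elements span $H^0(\cO,1)$, and they satisfy
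\[a^*a+b^*b=1=aa^*+q^{-2}bb^*.\]
The irreducible representations of the $C^*$-completion of $\cO$ are the characters with $|a|=1$ and $b=0$, and the representations on $\ell^2(\mathbb N)$ given by
\begin{equation}\label{eq:fock}
ae_n=(1-q^{2n+2})^{1/2}e_{n+1},\qquad be_n=\zeta q^{n+1}e_n,\qquad |\zeta|=1 .
\end{equation}

The homogeneous coordinate ring is the quantum plane generated by $a$ and $b$. It is a twist of a polynomial ring in the sense of \cite{Zh}, so $\coh(X_q)\simeq\coh(\mathbb P^1)$. The sheaves of length one are the cokernels $\cT_z$ of the maps $a-zb\colon\cO(-1)\to\cO$ for $z\in\bC$, and the cokernel $\cT_\infty$ of $b$.

\begin{thm}\label{thm:P1}
For $\g=\mathfrak{sl}_2$, the category $\Hol(X_q)$ is equivalent to the category of coherent sheaves on $\mathbb P^1$ with no torsion at $\infty$. Every holomorphic vector bundle is a direct sum of indecomposable ones, uniquely up to isomorphism and order. The indecomposables are the line bundles $\cO(n)^\an$ for $n\in\mathbb Z$, and one further bundle for each pair $(z,k)$ with $z\in\bC$ and $k\geq1$.
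\end{thm}
\begin{proof}
In the representations \eqref{eq:fock}, $a-zb$ is a compact perturbation of an isometry, so it has closed range. It is injective: for $z=0$ this is clear, and for $z\neq0$ it is triangular with nonzero diagonal. It is also nonzero in each character. Hence $(a-zb)^*(a-zb)$ is invertible in every irreducible representation, and therefore in the $C^*$-algebra. By Lemma \ref{lem:smooth}(b), $a-zb$ is left invertible in $\cA$, so $\cT_z\in\cV$.

Since $\cV$ is closed under extensions, it contains all torsion sheaves supported in $\bC$. An indecomposable torsion sheaf at $\infty$ is the cokernel of a power $b^k$. This element vanishes in the characters, so it is not left invertible, and the sheaf is not in $\cV$. The result follows from Theorem \ref{thm:gaga} and the classification of coherent sheaves on $\mathbb P^1$.
\end{proof}

For example, the sequence $0\to\cO(-1)^\an\to\cA\to\cT_z^\an\to0$ splits as a sequence of $\cA$-modules. So the free module of rank one carries the pairwise inequivalent holomorphic structures $\cO(-1)^\an\oplus\cT_z^\an$, for $z\in\bC$.

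Holomorphic left modules are defined by the rule $X(fm)=(X_{(1)}f)(X_{(2)}m)$ for $f\in\cA$.

\begin{prop}\label{prop:left}
For $\g=\mathfrak{sl}_2$ and $0<q<1$, there is a nonzero finitely generated projective holomorphic left module $M$ with $M^\alg=0$. In particular no twist of $M$ has a nonzero holomorphic section.
\end{prop}
\begin{proof}
Put $M=\{f\in\cA\mid fa=0\}$. It is stable under $B$, since $E(fa)=q\,(Ef)a$. Let $a'\in\cA_{-1}$ be a left inverse of $a$. Then $M=\cA(1-aa')$ is projective, and it is nonzero because $a$ is not invertible in \eqref{eq:fock}. Finally $M^\alg=M\cap\cO=0$, since $\cO$ is a domain.
\end{proof}

Replacing $q$ by $q^{-1}$ replaces $\cO$ by its opposite algebra, compatibly with $B$. So for $q>1$ our results hold for left modules instead.

\section{\texorpdfstring{Proof of Theorem \ref{thm:AB}}{Proof of the theorem on holomorphic sections}}\label{sec:proof}
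Throughout this section $\lambda\gg0$, and we write $\chi=\chi_\lambda$, $\epsilon=\epsilon_\lambda$, $\theta=\theta_\lambda$. The symbol $\lesssim$ denotes inequality up to a constant. The constant may depend on $\g$, on $q$, and on the bundles and maps fixed in the statement, but not on $\lambda$ or on the vectors involved. For a linear map $\omega$ from $B$ to a normed space we put
\[\|\omega\|=\max_{r,s}\|\omega(l_{rs})\|,\]
and similarly for bilinear maps.

\subsection{Approximate cocycles}
Let $N=\cA^n$, with the entrywise action of $U$. Consider a linear map $\omega\colon B\to N$ such that
\begin{equation}\label{eq:norm}
\omega(1)=0,\qquad \omega(KX)=K\omega(X),\qquad \omega(XK)=\chi(K)\omega(X)\qquad(K\in U^0).
\end{equation}
Then $\omega$ vanishes on $U^0$, and it sends elements of weight $\gamma$ to vectors of weight $\lambda+\gamma$. Its failure to be a cocycle is measured by
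\[\partial\omega(X,Y)=\omega(XY)-X\omega(Y)-\chi(Y)\omega(X).\]

\begin{lem}\label{lem:stab}
There is a vector $\eta\in N_\lambda$, depending linearly on $\omega$, such that
\[\|\eta\|\lesssim\theta^{-1}\|\omega\|,\qquad \|X\eta-\chi(X)\eta-\omega(X)\|\lesssim\theta^{-1}\|\partial\omega\|\]
for every entry $X$ of $L$.
\end{lem}
\begin{proof}
Let $\Gamma$ act on the isotypic component of type $V_\nu$ by $(C_\nu-C_\lambda)^{-1}$ if $\nu>\lambda$, and by $0$ otherwise. It preserves $N$ and commutes with $U$. By Lemma \ref{lem:L}(d), for each entry $l$ of $L$,
\begin{equation}\label{eq:green}
\|\Gamma\,\bar l\,\|\lesssim\sup_{\nu>\lambda}\frac{C_\nu^{1/2}}{C_\nu-C_\lambda}\lesssim\theta^{-1}.
\end{equation}
Define
\[\eta=\Gamma\sum_l\bar l\,\omega(l).\]
The first estimate follows from \eqref{eq:green}.

By the triangular decomposition and \eqref{eq:norm}, $\omega$ extends to $U$ in such a way that $\omega(YZ)=Y\omega(Z)$ for $Y\in U^-U^0$ and $Z\in B$. Fix an entry $X$ of $L$. By Lemma \ref{lem:L}(b) we can write
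\[X\bar l=\sum_{l',l''}n_l^{l'l''}\,\bar l'\,l'',\]
with scalars that do not depend on $\lambda$. Substituting
\[l''\omega(l)=\omega(l''l)-\chi(l)\omega(l'')-\partial\omega(l'',l)\]
gives
\[X\sum_l\bar l\,\omega(l)=\omega(XC)-\omega(XD)-\sum n_l^{l'l''}\,\bar l'\,\partial\omega(l'',l),\qquad D=\sum_l\chi(l)\,\bar l .\]
Only diagonal entries contribute to $D$. Hence $D\in U^0$ and $\chi(D)=C_\lambda$, so that $\omega(XD)=C_\lambda\omega(X)$. Since $C$ is central,
\[\omega(XC)=\sum_l\bar l\,\omega(lX)=C\omega(X)+\chi(X)\sum_l\bar l\,\omega(l)+\sum_l\bar l\,\partial\omega(l,X).\]
The vector $\omega(X)$ is either zero or of weight greater than $\lambda$, so $\Gamma(C-C_\lambda)\omega(X)=\omega(X)$. Applying $\Gamma$, we obtain
\[X\eta-\chi(X)\eta-\omega(X)=\sum_l\Gamma\,\bar l\,\partial\omega(l,X)-\sum n_l^{l'l''}\,\Gamma\,\bar l'\,\partial\omega(l'',l).\]
The second estimate now follows from \eqref{eq:green}.
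\end{proof}

\subsection{Correcting approximately holomorphic sections}
Let $M=p\cA^n$ be a holomorphic bundle. Let $\iota\colon M\to N$ be the inclusion and $\pi\colon N\to M$ the projection, so that $\pi\iota=\id$. These maps are $\cA$-linear, but in general not $B$-linear. We give $M$ the norms of $N$.

For two holomorphic bundles $M$ and $M'$, the algebra $B$ acts on $\Hom_\cA(M,M')$ by $X\phi=X_{(1)}\circ\phi\circ S(X_{(2)})$. By \eqref{eq:leibniz} the map $X\phi$ is again $\cA$-linear, and
\[X(\phi m)=(X_{(1)}\phi)(X_{(2)}m),\qquad X(\psi\phi)=(X_{(1)}\psi)(X_{(2)}\phi).\]
Every $\cA$-linear map is left multiplication by a matrix over $\cA$. It is therefore bounded in the $L^2$-norm, uniformly on all weight spaces.

The \emph{defect} of $m\in M_\lambda$ is the map
\[\delta_m\colon B\to M,\qquad \delta_m(X)=Xm-\chi(X)m .\]
By Lemma \ref{lem:L}(a), $m$ is holomorphic if and only if $\|\delta_m\|=0$. If $\phi$ is $\cA$-linear and preserves the grading, then
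\begin{equation}\label{eq:defect}
\delta_{\phi m}(X)=(X_{(1)}\phi)\,\delta_m(X_{(2)})+\phi^\lambda(X)\,m,\qquad \phi^\lambda(X)=\chi(X_{(2)})\,X_{(1)}\phi-\chi(X)\,\phi .
\end{equation}
The next lemma is the source of the small parameter, and it is where the choice of side enters.

\begin{lem}\label{lem:small}
If $\phi$ preserves the grading, then each $\phi^\lambda(l_{rs})$ is a scalar multiple of the fixed map $l_{rs}\phi$, by a scalar of modulus at most $\epsilon\theta$.
\end{lem}
\begin{proof}
We have $\chi(l_{ts})=\delta_{ts}q^{(\lambda,\xi_s)}$, so
\[\phi^\lambda(l_{rs})=q^{(\lambda,\xi_s)}\,(l_{rs}\phi-\delta_{rs}\phi).\]
Since $U^0$ acts trivially on $\phi$, this vanishes unless $\xi_r<\xi_s$. In that case $\xi_s>-2\rho$, and so $q^{(\lambda,\xi_s)}\leq\epsilon\theta$.
\end{proof}

We have $|\chi(l_{rs})|\leq\theta$ for all $r,s$. Combining \eqref{eq:sob} with \eqref{eq:defect} for $\phi=\iota$ therefore gives
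\begin{equation}\label{eq:elliptic}
\|m\|_1\lesssim\|\delta_m\|+\theta\|m\|,\qquad m\in M_\lambda .
\end{equation}
The embedding $\cH^1_\lambda\subseteq\cH^0_\lambda$ is compact, so $H^0(M,\lambda)$ is finite-dimensional. Only the components with $\nu\geq\lambda$ occur in weight $\lambda$, so we also have
\begin{equation}\label{eq:poincare}
\theta\|m\|\leq\|m\|_1,\qquad m\in M_\lambda .
\end{equation}

\begin{prop}\label{prop:correct}
For $\lambda\gg0$ there is a linear map $\mathsf r\colon M_\lambda\to H^0(M,\lambda)$ such that
\[\|m-\mathsf rm\|_1\lesssim\|\delta_m\| .\]
\end{prop}
\begin{proof}
Let $m\in M_\lambda$, and write $\delta=\delta_m$. Put $\beta(X)=\chi(X)\iota+\iota^\lambda(X)=\chi(X_{(2)})X_{(1)}\iota$, and define
\[\omega(X)=(X_{(1)}\iota)\,\delta(X_{(2)})=X(\iota m)-\beta(X)m .\]
This map satisfies \eqref{eq:norm}, and $\|\omega\|\lesssim\|\delta\|$. Since $\pi\iota=\id$,
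\begin{equation}\label{eq:back}
(X_{(1)}\pi)\,\omega(X_{(2)})=\delta(X).
\end{equation}
From $\beta(XY)=\chi(X_{(2)})\,X_{(1)}\beta(Y)$ we get
\[\omega(XY)-X\omega(Y)=X(\beta(Y)m)-\beta(XY)m=(X_{(1)}\beta(Y))\,\delta(X_{(2)}).\]
Subtracting $\chi(Y)\omega(X)$ leaves
\[\partial\omega(X,Y)=(X_{(1)}\iota^\lambda(Y))\,\delta(X_{(2)}).\]
By Lemma \ref{lem:small}, $\|\partial\omega\|\lesssim\epsilon\theta\|\delta\|$. So Lemma \ref{lem:stab} provides $\eta\in N_\lambda$ with
\[\|\eta\|\lesssim\theta^{-1}\|\delta\|,\qquad \|\delta_\eta-\omega\|\lesssim\epsilon\|\delta\| .\]
By \eqref{eq:defect} and \eqref{eq:back},
\[\delta_{\pi\eta}(X)-\delta(X)=(X_{(1)}\pi)\,(\delta_\eta-\omega)(X_{(2)})+\pi^\lambda(X)\,\eta .\]
When $X$ is an entry of $L$, both terms on the right have norm $\lesssim\epsilon\|\delta\|$. Hence, for $\lambda\gg0$, the vector $m'=m-\pi\eta$ satisfies
\[\|\delta_{m'}\|\leq\tfrac12\|\delta_m\|,\qquad \|m-m'\|_1\lesssim\|\delta_m\| ,\]
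where the second estimate uses \eqref{eq:elliptic}.

We iterate the linear map $m\mapsto m'$. The images of the iterates under $\iota$ converge in $(\cH^1_\lambda)^n$ to a vector $y$ with $\|\iota m-y\|_1\lesssim\|\delta_m\|$. Passing to the limit, $py=y$ and $ly=\beta(l)y$ for every entry $l$ of $L$, where $\beta(l)$ is viewed as a matrix over $\cA$.

If $y\in(\cH^k_\lambda)^n$, these equations, together with Lemma \ref{lem:smooth}(a) and \eqref{eq:sob}, give $y\in(\cH^{k+1}_\lambda)^n$. So $y$ is smooth, and $y=\iota(\mathsf rm)$ for some $\mathsf rm\in M_\lambda$. The map $\omega$ attached to $\mathsf rm$ vanishes on $\cL$. By \eqref{eq:back} so does the defect of $\mathsf rm$, and thus $\mathsf rm$ is holomorphic.
\end{proof}

\begin{cor}\label{cor:toeplitz}
Let $\tau\colon M'\to M$ be a grading-preserving $\cA$-linear map between holomorphic bundles. For $\lambda\gg0$ there is a linear map $\tau_\lambda\colon H^0(M',\lambda)\to H^0(M,\lambda)$ such that
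\[\|\tau_\lambda s-\tau s\|_1\lesssim\epsilon\theta\|s\| .\]
\end{cor}
\begin{proof}
Put $\tau_\lambda s=\mathsf r(\tau s)$. Since $s$ is holomorphic, \eqref{eq:defect} and Lemma \ref{lem:small} give $\|\delta_{\tau s}\|\lesssim\epsilon\theta\|s\|$.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm:AB}(B)]
Choose a grading-preserving $\cA$-linear section $\tau$ of $\phi$. By Corollary \ref{cor:toeplitz} and \eqref{eq:poincare},
\[\|\phi\tau_\lambda s-s\|\lesssim\epsilon\|s\|,\qquad s\in H^0(M'',\lambda).\]
For $\lambda\gg0$, the endomorphism $\phi\tau_\lambda$ of the finite-dimensional space $H^0(M'',\lambda)$ is therefore invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AB}(A)]
Finite-dimensionality was proved above. For generation we need an estimate in the $C^*$-norm that is uniform in $\lambda$.

Apply Corollary \ref{cor:toeplitz} to $\pi\colon N\to M$. Let $f_1,\dots,f_n$ be the standard basis of $N$. Let $(e_k)$ be an orthonormal basis of $\cO^\lambda_\lambda=H^0(\cA,\lambda)$, and put $\kappa=\kappa(\lambda,\lambda)\geq1$. Set
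\[s_{jk}=\pi_\lambda(f_je_k)\in H^0(M,\lambda),\]
and let $x\in p\Mat_n(\cA_0)$ be the matrix whose $j$-th column is $\kappa^{-1}\sum_k\iota(s_{jk})\,e_k^*$. The columns of $x$ lie in the submodule generated by $H^0(M,\lambda)$.

Fix $i$ and $j$, and let $b_k\in\cA_\lambda$ be the $i$-th coordinate of $\iota(s_{jk})-pf_je_k$. By \eqref{eq:bergman},
\[(x-p)_{ij}=\kappa^{-1}\sum_kb_ke_k^* .\]
Let $b_k^\nu$ be the component of $b_k$ in $\cO^\nu_\lambda$, where $\nu=\lambda+\gamma$ with $\gamma\in Q^+$. By Corollary \ref{cor:toeplitz} and Lemma \ref{lem:L}(d), the linear map $e_k\mapsto b_k^\nu$ has norm
\[\lesssim\epsilon\,\theta_\lambda/\theta_\nu=\epsilon\,q^{2(\rho,\gamma)}.\]
The Cauchy--Schwarz inequality for rows, followed by \eqref{eq:row} and \eqref{eq:kappa}, gives
\[|(x-p)_{ij}|\leq\kappa^{-1/2}\sum_\nu\Bigl|\sum_kb_k^\nu(b_k^\nu)^*\Bigr|^{1/2}
\lesssim\epsilon\sum_{\gamma\in Q^+}\mathsf p(\gamma)^{1/2}\,q^{(\rho,\gamma)}\lesssim\epsilon .\]
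For $\lambda\gg0$, the matrix $x+1-p$ is thus invertible in $\Mat_n(\cA_0)$, by Lemma \ref{lem:smooth}(b). Since $p(x+1-p)=x$, we obtain $p=x(x+1-p)^{-1}$. Hence the columns of $x$ generate $M$.
\end{proof}

\end{document}
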